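\documentclass{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Mr}{M_{\mathrm{reg}}}
\newcommand{\ti}{\widetilde}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Real}{Re}

\title[Kodaira singularities of Monge--Amp\`ere metrics]{Kodaira singularities of the Monge--Amp\`ere metric at a large complex structure limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the codimension two singularities of the Gromov--Hausdorff limits of an arbitrary polarized maximal degeneration of Calabi--Yau $n$-folds. Outside a set of Hausdorff dimension at most $n-3$, a singular point either is a focus-focus point, at which the metric has the Gross--Wilson asymptotics, or has a tangent cone with one of the seven Kodaira angles. We also show that, near every point with Euclidean tangent cone, the affine structure is described by finitely many walls and has unipotent monodromy.
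\end{abstract}

\maketitle

\section{Introduction}

The Strominger--Yau--Zaslow conjecture \cite{SYZ96} predicts that a Calabi--Yau $n$-fold close to a large complex structure limit is fibred by small tori. According to Gross--Wilson \cite{GW00} and Kontsevich--Soibelman \cite{KS06}, the Ricci-flat metrics should collapse to the base, which should be an integral affine manifold with a real Monge--Amp\`ere metric, singular in codimension two.

For K3 surfaces the singularities are understood. At the image of a nodal fibre the limit is $(-\log|z|+O(1))|dz|^2$ \cite{GW00,Lof05}. In general, the tangent cone at a singular point either is the plane, in which case the metric has this logarithmic form, or has one of the seven angles produced by Kodaira's list of singular fibres \cite{GTZ16,OO21,SZ21}. These results, like those for hyperk\"ahler manifolds \cite{TZ20}, depend on a complex structure on the base, which is not available for other Calabi--Yau manifolds.

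A second approach starts from the real Monge--Amp\`ere equation. For hypersurfaces it can be solved on the boundary of a simplex \cite{Li22,HJMM24}, and symmetry then gives smoothness outside codimension two and a $C^{1,\alpha}$ estimate \cite{AH23,AHJMM24}. Jonsson, McCleerey, Patram and Scott \cite{JMPS23} recovered the Gross--Wilson asymptotics in this setting when $n=2$, and asked how much more generally they hold. For an arbitrary maximal degeneration, Li \cite{Li23,Li26} and Blum--Liu \cite{BL26} have recently produced a Monge--Amp\`ere metric on an open set of full measure. Their results do not describe its complement, and that is the subject of this paper.

Let $M$ be a subsequential Gromov--Hausdorff limit of a polarized maximal degeneration of Calabi--Yau $n$-folds, $n\ge2$. Let $\Mr$ be the largest open set to which the Monge--Amp\`ere structure extends, and let $S=M\setminus\Mr$; precise definitions are in Section \ref{sec:limit}. We write $C_\theta$ for the flat two-dimensional cone of angle $\theta$.

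\begin{thm}\label{ThrmA}
The closed set $S$ has Hausdorff dimension at most $n-2$. Outside a subset of dimension at most $n-3$ (empty if $n=2$), each $p\in S$ is of one of the following two kinds.
\begin{enumerate}
\item[(i)] There is a harmonic homeomorphism $(z,\xi)$ from a neighborhood of $p$ onto a neighborhood of $0$ in $\C\times\R^{n-2}$, which takes $S$ to $\{z=0\}$ and is a diffeomorphism elsewhere. The monodromy around $S$ is an integral transvection, conjugate to $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)\oplus I_{n-2}$ with $b\geq1$. For some constant $h$,
\[
g=(-\log|z|+h)\,|dz|^2+|d\xi|^2+o(1)
\]
as $(z,\xi)\to0$ in any cone $|\xi|\le C|z|$.
\item[(ii)] Some tangent cone at $p$ is $\R^{n-2}\times C_\theta$, with
\[
\tfrac{\theta}{2\pi}\in\left\{\tfrac16,\tfrac14,\tfrac13,\tfrac12,\tfrac23,\tfrac34,\tfrac56\right\}.
\]
\end{enumerate}
\end{thm}

The dimension bound, predicted in \cite{GW00,KS06}, is a step on the way to the classification. The main difficulty is that the points in (i) are invisible to tangent cones: the tangent cone there is $\R^n$, while the affine lattice degenerates. We therefore need a structure theorem at all \emph{Euclidean points}, meaning points with tangent cone $\R^n$, with no assumption on the lattice. It holds without any exceptional set.

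\begin{thm}\label{ThrmB}
Let $p\in M$ be a Euclidean point and let $\pp<\infty$. There are a neighborhood $U$ of $p$, a homeomorphism $x$ of $(U,p)$ onto a ball $(B,0)\subset\R^n$, finitely many rational hyperplanes through $0$, and a continuous function $\vp$ on $U$, with the following properties.
\begin{enumerate}
\item[(i)] Each chamber cut out by the hyperplanes lies in $\Mr$. On it, $x$ is an integral affine chart, $g=D^2\vp$, and $\vp\in W^{2,\pp}$ up to the boundary.
\item[(ii)] On $U\cap\Mr$, the function $\vp$ is a smooth potential for $g$, the map $x$ is piecewise integral affine with finitely many possible jumps of its differential, and the linear monodromy is unipotent.
\end{enumerate}
\end{thm}

To prove this, we attach sections of powers of the polarization to $\pm$ a reduced basis of the lattice, and take logarithms to get functions $x_j^\pm$. A Monge--Amp\`ere mass estimate bounds determinants of their slopes. These determinants are integers, so the small ones vanish, and this forces $x_j^++x_j^-$ to depend only on $x_1^+,\dots,x_{j-1}^+$. This is a tropical, iterated form of the local models $xy=f$ of Gross--Siebert \cite{GS11}.

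Several of our tools come from elsewhere. The use of H\"ormander's estimate near a tangent cone follows Donaldson--Sun \cite{DS14}. Comparing collapsed fibres along gradients of harmonic functions is an idea of Kapovitch--Wilking \cite{KW11}, and the covering argument in Lemma \ref{cubic} is modelled on \cite{BNS22}. The partial Legendre transform, which gives the isothermal coordinates of \cite{JMPS23} when $n=2$, is combined with a Caffarelli--Savin type iteration. We do not address the uniqueness of $M$, its identification with the essential skeleton, or finer asymptotics in case (ii) of Theorem \ref{ThrmA}.

Section 2 recalls what is known about $M$. Section 3 constructs the sections, and Section 4 studies them at the scale of the fibres. Section 5 proves the triangular relations. Theorem \ref{ThrmB} is proved in Section 6, and Theorem \ref{ThrmA} in Section 7.

\section{The Limit Space}\label{sec:limit}

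In this section we fix normalizations and state the results that we use.

\subsection{The Generic Region}

Let $X\to\mathbb D^*$ be a meromorphic degeneration of smooth projective $n$-folds with a nowhere vanishing holomorphic volume form, and let $L$ be relatively ample. We assume that it is maximal, i.e.\ that its essential skeleton has dimension $n$. Put $dd^c=2\sqrt{-1}\p\bar\p$ and $\ve=c/|\log|t||$. Let $\omega$ be the Ricci-flat K\"ahler form on $X_t$ in $2\pi\ve\,c_1(L)$, and put $\mm=(2\pi\ve)^{-n}\mathrm{vol}$. Give $L$ a Hermitian metric such that $dd^c(\ve\log|s|)=-k\omega$ away from the zeros of any $s\in H^0(L^k)$. The trace of $dd^cu$ is $\Delta u$.

\begin{thm}[{\cite{Li23}, \cite[\S\S1--2]{Li26}, \cite{BL26}}]\label{Li}
After a finite base change, and for a suitable $c$, there are a finite disjoint union $M_0$ of open subsets of $\R^n$ and a smooth function $\vp$ on $M_0$, with $g:=D^2\vp>0$ and $\det D^2\vp=1$, such that the following holds. For $U\Subset M_0$ and small $t$, the tube
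\[
T_U=\{w\in(\C^*)^n: x:=\ve\log|w|\in U\}
\]
embeds holomorphically in $X_t$, compatibly with inclusions. On it $L$ has a trivializing section of norm $e^{-\vp_t/\ve}$, where $\vp_t\to\vp(x)$ smoothly in the local coordinates $\ve\log w$. Moreover $\limsup_{t\to 0}\mm(X_t\setminus T_U)\to0$ as $U$ exhausts $M_0$.
\end{thm}

The diameters are bounded \cite{LT24}. Fix $t_i\to0$ such that $X_i=X_{t_i}$ converges to $M$. All further limits in $i$ are taken along a fixed nonprincipal ultrafilter, which also gives the meaning of ``for large $i$''. We often drop the index $i$, and use the same notation for corresponding balls in $X_i$ and $M$.

The space $M$ is $\mathrm{RCD}(0,2n)$, and $M_0$ is an open subset of full measure on which $\mm$ is the Riemannian volume. Hence $\Delta=\operatorname{tr}\operatorname{Hess}$ almost everywhere, and the improved Bochner inequality \cite{Gig18} shows that $M$ is $\mathrm{RCD}(0,n)$. By \cite{BGHZ23}, it is noncollapsed, with $\mm=\cH^n$.

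On $M_0$ consider the lattices
\[
\widehat\Lambda=\{(k,\ m\cdot dx-k\,d\vp):k\in\Z,\ m\in\Z^n\},\qquad \Lambda=\widehat\Lambda\cap\{k=0\}\subset T^*M_0 .
\]
The lattice $\Lambda$ has covolume one; let $\lambda_1$ be the length of its shortest nonzero vector. A point belongs to $\Mr$ if, near it, $M$ is a smooth Riemannian manifold with a chart $x$ and a potential $\vp$ such that $g=D^2\vp$, $\det D^2\vp=1$, and the formula above gives the same $\widehat\Lambda$ over $M_0$. Thus $\Lambda$ and $\widehat\Lambda$ extend to $\Mr$.

\subsection{Almost Euclidean Balls}

We freely use the Poincar\'e, segment, mean value and gradient inequalities, and the cutoff functions of \cite{CC96}, on $X_i$ and on $M$. We write $\Psi$ for a quantity tending to $0$ with a parameter $\delta$, other parameters being fixed. A \emph{$\delta$-splitting map} on a ball $B_r$ is a harmonic map $y$ to $\R^n$ with $|\nabla y|\le C$ and
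\[
\fint_{B_r}|\langle\nabla y^a,\nabla y^b\rangle-\delta^{ab}|+r^2\fint_{B_r}|\nabla^2y|^2\le\delta .
\]
We need the following facts.

\smallskip
(F1) Tangent cones of $M$ are noncollapsed metric cones. The set of points where none of them splits off $\R^{k+1}$ has dimension at most $k$ \cite{DG18}.

(F2) Suppose that $\cH^n(B_{10r}(p))$ is at least $1-\delta$ times the Euclidean value. Then all balls in $B_{9r}(p)$ are $\Psi$-close to Euclidean balls, relative to their radius. There is a $\Psi$-splitting map $y$ on $B_{4r}(p)$, which is a limit of $\Psi$-splitting maps $y_i$ on $X_i$. Any $\Psi$-splitting map on $B_{4r}(p)$ is a $\Psi r$-Gromov--Hausdorff approximation, and maps $B_{3r}(p)$ homeomorphically onto an open set. On any ball $B_\rho(q)\subset B_{3r}(p)$, the map $Ty$ is $\Psi$-splitting for a matrix $T$ with $|T^{\pm1}|\le2(r/\rho)^\Psi$, and so is $Ty_i$ for large $i$. See \cite{CC96,CJN21,BNS22,HP22}.
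\smallskip

We call $B_r(p)$ \emph{$\delta$-Euclidean} if $\cH^n(B_{r/\delta}(p))$ is at least $1-\delta$ times the Euclidean value. Then $y$, with $y(p)=0$, is available on any prescribed multiple of $B_r(p)$. Over $M_0$, harmonic functions converge smoothly on local covers to functions of $x$. Consequently
\begin{equation}\label{lagr}
H^{ab}:=\langle\nabla y_i^a,\nabla y_i^b\rangle+\sqrt{-1}\,\omega(\nabla y_i^a,\nabla y_i^b)\quad\text{satisfies}\quad \operatorname{Im}H\to0\text{ in }L^1 .
\end{equation}

\begin{lem}\label{noboundary}
No sequence of rescaled balls of $M$ converges to a ball centered on the boundary of a half-space.
\end{lem}
\begin{proof}
On the tubes, the unit holomorphic volume forms $\Omega_i$ converge to $e\bigwedge_a\ve\,d\log w_a$, up to a fixed normalization, with $e$ locally constant and $|e|=1$. Let $u_1,\dots,u_n$ be Lipschitz on a ball, with $u_1$ of compact support. Lift them to uniformly Lipschitz functions on $X_i$ and integrate $du_1\wedge\dots\wedge du_n\wedge\Omega_i$. Stokes' theorem and the weak continuity of Jacobians give $\int_{M_0}e\,du_1\wedge\dots\wedge du_n=0$. By the area formula, for a Lipschitz map $u:\overline B_r\to\R^n$ the function
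\[
a\mapsto\sum_{u(q)=a}e(q)\operatorname{sign}\det du(q)
\]
is therefore a.e.\ constant on each component of $\R^n\setminus u(\p B_r)$.

If $B_r$ is close to a half-ball, take $u$ close to the Gromov--Hausdorff approximation and equal to a splitting homeomorphism on a small interior ball. The sum then has modulus one near the image of the center of this ball, and vanishes well inside the opposite half-ball. This is a contradiction.
\end{proof}

By (F1), the non-Euclidean points therefore have dimension at most $n-2$.

\section{Tropical Sections}

If $s_i\in H^0(X_i,L^k)$ and $u_i=\ve\log|s_i|$ is bounded in $L^1(\mm)$, we call $u=\lim u_i$ a \emph{tropical section of level $k$}. It satisfies $\Delta u\ge-nk$. Laurent expansion shows that, locally on $M_0$, the function $u+k\vp$ is a finite maximum of affine functions with integer slopes, and that $s_i$ is asymptotic to a monomial away from the corners. In this section we estimate tropical sections and construct them with prescribed slopes.

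\subsection{Convexity and H\"older Continuity}

\begin{lem}\label{basic}
Let $y$ be a smooth map from an open subset of $X_i$ to $\R^n$ with $|\nabla y|\le C$, and define $H$ as in \eqref{lagr}. Let $v$ be bounded and $\kappa\omega$-psh. Let $\zeta\ge0$ be a smooth symmetric matrix function on $\R^n$ such that $\zeta(y)$ has compact support. Then
\[
\int v\,(\p_a\p_b\zeta^{ab})(y)\det H\,d\mm\ge-C\int\Big(\kappa|\zeta|+|v||D\zeta||dd^cy|+|v||\zeta||dd^cy|^2\Big)d\mm .
\]
\end{lem}
\begin{proof}
Let $\Theta_{ab}$ be the product of the $\p y^c$, $c\ne a$, and the $\bar\p y^d$, $d\neq b$. Normalize it so that its product with $2\sqrt{-1}\p y^a\wedge\bar\p y^b$ is $\det H\,d\mm$. Then $\Theta=\zeta^{ab}(y)\Theta_{ab}$ is a positive form, so $\int(\kappa\omega+dd^cv)\wedge\Theta\ge0$. Move $dd^c$ onto $\Theta$. No third derivatives of $y$ occur, because $dd^cy$ is closed.
\end{proof}

Call $B_\rho(z)\subset X_i$ \emph{$\eta$-flat} if $B_{10\rho}(z)$ carries an $\eta$-splitting map which is an $\eta\rho$-Gromov--Hausdorff approximation to the Euclidean ball and satisfies $\fint|\operatorname{Im}H|\le\eta$. For a $\kappa\omega$-psh function $v$, put
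\[
\mathcal O(\rho)=\fint_{B_\rho(z)}\Big|v-\fint_{B_\rho(z)}v\Big|+\kappa\rho^2 .
\]

\begin{lem}\label{holder}
For $\alpha<1$ there are $\eta$ and $C$ such that $\mathcal O(\rho')\le C(\rho'/\rho)^\alpha\mathcal O(\rho)$ whenever $B_s(z)$ is $\eta$-flat for all $s\in[\rho',\rho]$.
\end{lem}
\begin{proof}
It is enough to prove $\mathcal O(\theta\rho)\le\theta^\alpha\mathcal O(\rho)$ for one small $\theta$. Consider a sequence with $\eta\to0$, normalized so that $\rho=\mathcal O(1)=1$ and $\fint v=0$. We have $\Delta v\ge-n\kappa$. So on $B_{3/4}$ the functions $v$ are bounded above and bounded in $L^{1+c}$, and their truncations $\max(v,-j)$ are bounded in $W^{1,2}$. A subsequence thus converges in $L^1$ to a function on the Euclidean ball. By Lemma \ref{basic}, applied to the truncations, its Hessian is at least $-C$. It is therefore $C$-Lipschitz on $B_{1/2}$, and $\mathcal O(\theta)\le C\theta$ in the limit. Choose $\theta$ with $C\theta<\theta^\alpha$.
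\end{proof}

From now on $\alpha\in(7/8,1)$, and $\delta$ is small in terms of $\alpha$. By \eqref{lagr} and Campanato's criterion, limits $u$ of $\kappa\omega$-psh functions satisfy a scale invariant $C^\alpha$ estimate on $\delta$-Euclidean balls. The mean value inequality gives $\lim u_i(z_i)\le u(\lim z_i)$.

\subsection{Construction of Sections}

Let $B_r(p)$ be $\delta$-Euclidean.

\begin{lem}\label{envelope}
Let $G\in C_c^\infty(\R^n)$ satisfy $I+D^2G>0$, and let $G_r=r^2G(y/r)$, extended by zero. There are continuous $\omega$-psh functions $\psi_i\le G_r$ on $X_i$ whose limit equals $G_r$ outside a set of measure $\Psi r^n$, and is within $\Psi r^2$ of $G_r$ on $B_{100r}(p)$.
\end{lem}
\begin{proof}
Let $\psi_i\ge\min G_r$ be the largest $\omega$-psh function below $G_r$. By \cite{Ber09} it is $C^{1,1}$, and its Monge--Amp\`ere measure is the restriction of $(\omega+dd^cG_r)^n$ to the contact set. The density $J$ of $(\omega+dd^cG_r)^n$ with respect to $\omega^n$ is at most $(1+\Delta G_r/n)^n\le C$ on that set. It equals $1$ outside the support of $G_r$. By \eqref{lagr}, it is within $\Psi$ of $J_0=\det(I+D^2G)(y/r)$ outside a set of measure $\Psi r^n$.

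Since $\int_{\R^n}(\det(I+D^2G)-1)=0$, we have $|\int(J_0-1)\,d\mm|\le\Psi r^n$. The total Monge--Amp\`ere mass is $\int\omega^n$, so the integral of $J_0$ off the contact set is at most $\Psi r^n$. The uniform bound follows from the $C^\alpha$ estimate.
\end{proof}

For a tropical section of level $k$, define
\[
\|u\|=kr+r^{-1}\osc_{B_{8r}(p)}u .
\]
For $\sigma\in T_q^*M$, let $\ell_\sigma$ be the linear combination of the functions $y^a-y^a(q)$ with $d\ell_\sigma(q)=\sigma$.

\begin{lem}\label{sections}
Fix $D$. For $q\in M_0\cap B_r(p)$ outside a set of measure $\Psi r^n$, the frame $dy(q)$ is $\Psi$-close to orthonormal and the following holds. For every $(k,\sigma)\in\widehat\Lambda_q$ with $k\ge1$ and $|\sigma|\le Dkr$, there is a tropical section $u$ of level $k$ with
\[
u(q)=0,\qquad du(q)=\sigma,\qquad u\le\ell_\sigma+kr^2\ \text{ on }B_{100r}(p).
\]
Any sum of such sections, of total level $k$ and total slope $\sigma$, satisfies $\|u\|\le C(n)(kr+|\sigma|)$.
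\end{lem}
\begin{proof}
Apply Lemma \ref{envelope} to $2n$ functions which equal $\pm4nDy^a$ on the ball of radius $101$ and have $|D^2G|<1/2$. Take $q$ in all the contact sets. A limit $\psi$ has $\psi+\vp$ convex near $q$, so it is differentiable at a contact point, with the differential of $G_r$. A convex combination $\psi=\lim\psi_i$ thus satisfies $\frac k2d\psi(q)=\sigma$ and $\frac k2(\psi-\psi(q))\le\ell_\sigma+kr^2$.

Write $\sigma=m\cdot dx-k\,d\vp$. The function $2m\cdot x-2k\vp-k\psi$ is strictly concave near $q$ and has its maximum there. Multiply $w^m$ by a constant so that this maximum is zero. We claim that, for a small neighborhood $U$ of $q$,
\begin{equation}\label{skoda}
\int_{T_U}e^{-k(\psi_i-\psi)/\ve}d\mm\le e^{o(1)/\ve}.
\end{equation}
The torus averages of the psh functions $f_i=k(\vp_{t_i}+\psi_i)$ are convex. They converge to $f=k(\vp+\psi)$, so their gradients vary little on $U$. Hence $dd^cf_i/\ve$ has small mass on each ball of fixed size in the coordinates $\log w$. On a smaller such ball, still containing a fundamental domain, $f_i/\ve$ is the sum of a pluriharmonic function and a psh function $f'$ of small $L^1$ norm. Skoda's theorem gives $\int e^{-f'}\le C$. The pluriharmonic part is $(f+o(1))/\ve$ by Harnack's inequality, since $f_i\le f+o(1)$ and the averages converge. Summing over balls proves \eqref{skoda}.

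Let $\chi(x)$ be supported in $U$ and equal to $1$ near $q$. With the weight $e^{-k\psi_i/\ve}$, the form $\bar\p(\chi w^m)$ has $L^2$ norm at most $e^{-c/\ve}$. The curvature is at least $k\omega/\ve$, so H\"ormander's theorem corrects $\chi w^m$ to a holomorphic section $s_i$, with an exponentially small error. Then $s_i$ is asymptotic to $w^m$ near the fibre over $q$, and its weighted norm is $e^{o(1)/\ve}$. Thus $u\le k\psi/2$, with equality at $q$. Now subtract a constant.

For the last claim, $u-\ell_\sigma-kr^2$ is nonpositive, equals $-kr^2$ at $q$, and has Laplacian at least $-nk$. Its mean on $B_{50r}$ is therefore $O(kr^2)$, and the H\"older estimate with exponent $15/16$ applies.
\end{proof}

\section{The Geometry at the Scale of the Fibres}

We do not yet know anything about $M\setminus M_0$. In this section we show that, outside a very small set, $X_i$ nevertheless looks like a flat $(\C^*)^n$ at scale $\ve$, and sections look like Laurent polynomials. We fix a $\delta$-Euclidean ball $B_r(p)$ and a small $\rho_0\ll r$. Until Lemma \ref{mass}, constants $C$ may depend on $r$ and on the sections considered, but not on $i$ or $\rho_0$.

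\subsection{Good Points}

Put $\gamma=1/2$; the proof of Lemma \ref{fibre} works for any $\gamma\in(0,1/2]$ if $\delta$ is small in terms of $\gamma$. For $z\in B_{6r}\subset X_i$, let $\rho(z)\in[\ve,\rho_0]$ be minimal such that
\[
s^2\fint_{B_s(z)}|\nabla^2y|^2\le s^\gamma\qquad\text{for }\rho(z)<s\le\rho_0 .
\]
Call $z$ \emph{good} if $\rho(z)=\ve$. By Vitali's lemma, the other points are covered by balls $B_{5\rho_j}(z_j)$, with $\rho_j=\rho(z_j)$ and
\begin{equation}\label{vitali}
\sum_j\rho_j^{\gamma-2}\,\mm(B_{\rho_j}(z_j))\le C .
\end{equation}

\begin{lem}\label{fibre}
Suppose that $\rho(z_i)\le\ell_i\to0$.
\begin{enumerate}
\item[(a)] If $\ell_i/\ve\to\infty$, then $B_{\ell_i}(z_i)$ is $o(1)$-flat and has measure comparable to $\ell_i^n$.
\item[(b)] If $\ell_i=\ve$, then $(X_i,\ve^{-2}g,z_i)$ converges smoothly to $(\C^*)^n$ with a flat metric $G_{ab}\,d\log w_a\,d\log\bar w_b$, where $G$ is real and $\det G=1$.
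\end{enumerate}
\end{lem}
\begin{proof}
Use (F2) to normalize $y$ on $B_{\rho_0}(z_i)$, obtaining $\ti y$, and define $H$ using $\ti y$. Then
\begin{equation}\label{dini}
s^2\fint_{B_s(z_i)}|\nabla^2\ti y|^2\le Cs^{\gamma/2}\qquad\text{for }\rho(z_i)\le s\le\rho_0 .
\end{equation}
Sum the Poincar\'e inequality over dyadic radii. This shows that $H$ stays close to $I$ in the mean on all these balls. With \eqref{lagr}, it shows that at scale $\ell_i$ the matrix $H$ converges in the mean to a real constant. The rescaled limit thus splits as $\R^n\times Y$, with a product measure.

For $\ell=a\ell_i$, put $\mathcal V(z)=\int(1-d(z,z')/\ell)_+\,d\mm(z')$. The function $\log\mathcal V$ is $C/\ell$-Lipschitz. The fields $V=\nabla\ti y^b$ and $V=J\nabla\ti y^b$ are divergence free, so we may differentiate $\mathcal V$ by moving both $z$ and $z'$ along $V$. The derivative of $d(z,z')$ is at most the integral of $|\nabla V|$ along the geodesic. The segment inequality gives, for $s\ge\ell$,
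\[
\fint_{B_s}|V\log\mathcal V|\le C\fint_{B_{10s}}|\nabla^2\ti y| .
\]
These fields form a frame where $H$ is near $I$. Let $\chi(H)$ be a cutoff to this region, let $\mathcal V_*$ be a constant, and put $f=\chi(H)\min(1,|\log(\mathcal V/\mathcal V_*)|)$. Then $s\fint_{B_s}|\nabla f|\le Cs^{\gamma/4}$. Hence $f$ is constant in the rescaled limit, and
\begin{equation}\label{compare}
\Big|\fint_{B_s(z_i)}f-\fint_{B_\rho(z_i)}f\Big|\le C\rho^{\gamma/4}\qquad\text{for }\max(\ell,\rho(z_i))\le s\le\rho\le\rho_0/10 .
\end{equation}
Here $C$ is independent of $a$ and $\mathcal V_*$. For fixed $\rho$, the limit of the second average is computed over $M_0$.

In case (a), take $\mathcal V_*=\int_{\R^n}(1-|x|/\ell)_+$. Then $f\to0$ over $M_0$. Letting $\rho\to0$ in \eqref{compare}, we find that $\mathcal V/\mathcal V_*\to1$ at $z_i$, for every $a$. Letting $a\to\infty$ and $a\to0$ shows that the measure on $Y$ is a unit point mass. So $Y$ is a point.

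In case (b), first fix a small $\rho$. Choose $a$ below the injectivity radius of the rescaled torus fibres over most of $B_\rho$, and let $\mathcal V_*$ be the value of $\mathcal V$ in $\R^{2n}$. By \eqref{compare}, $\mathcal V$ is almost maximal at every point of the limit, so the convergence is smooth \cite{And90}. The limit has the parallel frame $\nabla\ti y,J\nabla\ti y$, and $\ti y$ is single valued on it. It is therefore $\C^n/\Pi$, with $\Pi\subset\sqrt{-1}\R^n$ discrete. Finally, use \eqref{compare} with the constant $\mathcal V_*$ of case (a), letting $a\to\infty$ and then $\rho\to0$. This shows that $\Pi$ has rank $n$ and covolume $(2\pi)^n$.
\end{proof}

By a diagonal argument, there is $R=R(\rho_0)$ such that, for large $i$ and all $z$, the ball $B_s(z)$ is $\eta$-flat whenever $\max(\rho(z),R\ve)\le s\le10r$. Let $u_i=\ve\log|s_i|$ define a tropical section $u$ of level $k$, and put $\nu_i=(\Delta u_i+nk)\mm$. Lemma \ref{holder} and a cutoff function give, in this range,
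\begin{equation}\label{decay}
\mathcal O(s)\le Cs^\alpha,\qquad \nu_i(B_s(z))\le Cs^{\alpha-2}\mm(B_s(z)).
\end{equation}
For $\rho(z)\le s\le R\ve$, the same bounds hold with a constant depending on $R$.

\begin{lem}\label{connected}
For large $i$ there is a connected set $\mathcal G_i$ of good points such that
\[
\lim_i\,(\mm+\nu_i)(B_{5r}\setminus\mathcal G_i)\le C\rho_0^{1/6}.
\]
\end{lem}
\begin{proof}
By \eqref{vitali}, there is a $C/\ve$-Lipschitz function $0\le\chi\le1$ vanishing on the balls $B_{5\rho_j}(z_j)$, with $\int(|\nabla\chi|^{4/3}+1-\chi)\le C\rho_0^{1/6}$. Apply the Poincar\'e inequality to $\chi1_\Omega$, for $\Omega$ any union of components of $\{\chi>0\}\cap B_{6r}$. It shows that one component $\mathcal G_i$ has all but $C\rho_0^{1/6}$ of the measure.

Let $z\in B_{5r}\setminus\mathcal G_i$ be good. Then $\chi1_{\mathcal G_i}$ is at most $1/2$ on $B_{c\ve}(z)$, and has mean near $1$ on $B_r(z)$. Summing over dyadic radii, we find $s\in[c\ve,r]$ with
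\[
\int_{B_s(z)}|\nabla\chi|^{4/3}\ge cs^{-5/4}\mm(B_s(z)).
\]
Together with \eqref{vitali}, this covers $B_{5r}\setminus\mathcal G_i$ by balls of radii $s_j$ to which \eqref{decay} applies, with $\sum s_j^{-5/4}\mm(B_{s_j})\le C\rho_0^{1/6}$. Now use $\alpha-2>-5/4$. The balls of radius $O(\ve)$ contribute $o(1)$.
\end{proof}

\subsection{Profiles of Sections}

\begin{lem}\label{lipschitz}
Let $z_i$ be good and $c_i=\sup_{B_\ve(z_i)}u_i$. Then
\[
u_i\le c_i+O(\ve)+C\rho_0^{\alpha-1}d(z_i,\cdot)\quad\text{on }B_{\rho_0/100}(z_i).
\]
Moreover $|\nabla u|\in L^\pp(B_{5r})$ for $\pp<1/(1-\alpha)$.
\end{lem}
\begin{proof}
Put $v=(u_i-c_i)_+$. By \eqref{decay} and the mean value inequality, $v\le Cs^\alpha$ on $B_s(z_i)$ for $s\ge R\ve$, after increasing $R$. Normalize $\ti y(z_i)=0$. Let $\Phi\ge0$ be supported in the unit ball and equal to $1$ on the ball of radius $3/4$, and put
\[
a(s)=s^{-n}\int_{B_{2s}(z_i)}v\,\Phi(\ti y/s)\det H\,d\mm .
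\]
The second derivative in $s$ of $s^{-n}\Phi(y/s)$ is $\p_a\p_b\zeta^{ab}$, where $\zeta^{ab}=s^{-n-2}y^ay^b\Phi(y/s)$. Lemma \ref{basic} and \eqref{dini} give $a''\ge-Cs^{\alpha-15/8}$, which is integrable at $0$. Since $0\le a\le Cs^\alpha$, we have $a'\le C\rho_0^{\alpha-1}$ at some point of $[\rho_0/25,\rho_0/20]$, and hence at all smaller $s\ge R\ve$.

The mean oscillation of $H$ on $B_s$ is $O(s^{1/8})$, so the mean value inequality gives
\[
\sup_{B_{s/4}}v\le Ca(s)+Cs^{\alpha+1/8}\le Ca(R\ve)+C\rho_0^{\alpha-1}s .
\]
If $a(R\ve)/\ve\to\infty$, then $v/a(R\ve)$ converges to a bounded psh function on $(\C^*)^n$. This is constant, and it vanishes on the unit ball, which contradicts its normalization. Thus $a(R\ve)=O(\ve)$.

As $c_i\to u(\lim z_i)$, we get $|\nabla u|\le C\rho_0^{\alpha-1}$ at almost every limit of good points. By \eqref{vitali}, the remaining points have measure at most $C\rho_0^{3/2}$. Varying $\rho_0$ gives the $L^\pp$ bound.
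\end{proof}

At scale $\ve$ the curvature of $L$ tends to zero. So at good points the sections $e^{-c_i/\ve}s_i$ converge smoothly to a nonzero holomorphic section of a flat unitary line bundle on $(\C^*)^n$, of polynomial growth. Thus $(u_i-c_i)/\ve$ converges to
\[
U=\log|F(w)|+\sigma\cdot\log|w|,
\]
where $F$ is a Laurent polynomial and $\sigma\in\R^n$. We call $U$ the \emph{profile} of the section at $(z_i)$. Profiles add under products of sections, up to constants, and $\sigma$ depends only on the level, modulo $\Z^n$. For a fixed finite collection of sections and fixed $\rho_0$, a diagonal argument shows that the tuples of profiles, together with the metrics $G$, form a compact family, with Laurent polynomials of bounded degree.

\begin{lem}\label{mass}
Let $\Xi(t)=\frac12\log(1+e^{2t})$. The profiles of tropical sections $u_1,\dots,u_n$ at any good sequence satisfy, for all real $a_j$,
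\[
\int_{(\C^*)^n}\bigwedge_jdd^c\,\Xi(U_j-a_j)\le C(n)\prod_j\|u_j\| .
\]
\end{lem}
\begin{proof}
Put $v_j=\ve\,\Xi((u_{j,i}-c_{j,i})/\ve-a_j)$. This function is smooth and $k_j\omega$-psh, and $0\le v_j\le r\|u_j\|$ near $\overline B_{7r}$ for large $i$. Lemma \ref{envelope} gives $\omega$-psh functions $\psi_i$ which are at most $-cr^2$ near $\p B_{7r}$, and whose limit is at least $cr^2$ on $B_{6r}$. For a small $c'=c'(n)$, the function
\[
f=\tfrac12\psi_i+c'r\sum_jv_j/\|u_j\|
\]
is $\omega$-psh, and is negative near $\p B_{7r}$. So $\max(f,0)$ extends by zero from $B_{7r}$ to an $\omega$-psh function on $X_i$. Comparing total masses,
\[
\frac{(c'r)^n}{\prod\|u_j\|}\int_{B_{7r}\cap\{\psi_i>0\}}\bigwedge_j(k_j\omega+dd^cv_j)\le\int_{B_{7r}}\omega^n\le C(\ve r)^n .
\]
By Lemma \ref{holder}, $\psi_i>0$ on all but a vanishing fraction of $B_{R'\ve}(z_i)$, for every $R'$. Divide by $\ve^n$, and let $i\to\infty$ and then $R'\to\infty$.
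\end{proof}

We will use this in the following form. Suppose that, along some sequence of tuples of profiles and of holomorphic embeddings of larger and larger parts of $(\C^*)^n$, the pullback of $U_j$ converges up to constants to $m_j\cdot\log|w|$. For these limits, the integral in Lemma \ref{mass} is $(2\pi)^n|\det(m_j)|$. By Fatou's lemma,
\begin{equation}\label{det}
|\det(m_1,\dots,m_n)|\le C(n)\prod_j\|u_j\| .
\end{equation}
By multilinearity this extends to differences of sections, if we add their norms.

\section{Triangular Coordinates}

Let $B_r(p)$ be $\delta$-Euclidean and let $q$ be as in Lemma \ref{sections}. Choose a reduced basis $m_1,\dots,m_n$ of $\Lambda_q$, with lengths $\lambda_1\le\dots\le\lambda_n$ and $\prod\lambda_j\le C(n)$. In this section we assume that there is $(k,\sigma)\in\widehat\Lambda_q$ with
\begin{equation}\label{BS}
k\ge1,\qquad|\sigma|\le Dkr,\qquad\tau:=kr+|\sigma|\le\lambda_1/E .
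\end{equation}
Here $E$ is larger than a dimensional constant, and $\delta$ is small in terms of $D$ and $E$. Constants $C$ depend only on $n$; in particular, they do not depend on $\lambda_n/\lambda_1$.

Let $N_j=\lceil\lambda_j/(E\tau)\rceil$. Lemma \ref{sections}, with $3E(1+D)$ in place of $D$, gives tropical sections $u_0$ and $u_j^\pm$ attached to $(k,\sigma)$ and to $(N_jk,N_j\sigma\pm m_j)$. They satisfy
\begin{equation}\label{sizes}
\|u_j^\pm\|\le C\lambda_j,\qquad N_j\|u_0\|+\|u_j^++u_j^-\|\le C\lambda_j/E .
\end{equation}
Define
\[
x_j^\pm=u_j^\pm-N_ju_0,\qquad x_j=x_j^+,\qquad P_j=x_j^++x_j^- .
\]
The upper bounds for $u_j^\pm$ and the two-sided bound for their sum give
\begin{equation}\label{linear}
|x_j-\ell_{m_j}|\le C\lambda_jr/E\quad\text{on }B_{8r}.
\end{equation}

\begin{prop}\label{triangular}
On $B_{5r}$ the following hold.
\begin{enumerate}
\item[(a)] $\Delta u_0=-nk$. In particular, the functions $x_j^\pm$ are subharmonic.
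\item[(b)] Almost everywhere, $dx_1,\dots,dx_n$ is a basis of $\Lambda$.
\item[(c)] If $u$ has level $Nk$ and $\|u\|+N\|u_0\|\le\lambda$, then almost everywhere $d(u-Nu_0)=\sum t_l\,dx_l$, with integers $|t_l|\le C\lambda/\lambda_l$. In particular, $dP_j$ is a bounded integral combination of those $dx_l$ with $\lambda_l\le C\lambda_j/E$, so that $l<j$.
\end{enumerate}
\end{prop}

The proof is a continuity argument along $\mathcal G_i$. Let $f_j=s_j^+/s_0^{N_j}$ be the meromorphic function underlying $x_j$. At a good sequence it converges, up to a constant factor, to the rational function $F_j^+/F_0^{N_j}$, which we also call $f_j$. Put $X_j=\log|f_j|$ and
\[
\mathcal W=\frac{d\log f_1\wedge\dots\wedge d\log f_n}{d\log w_1\wedge\dots\wedge d\log w_n}.
\]

\begin{lem}\label{gap}
Suppose that a sequence of tuples of profiles of $u_0,u_j^\pm$ converges to one with $|\mathcal W|\equiv1$. Then, far out in the sequence, $F_0$ is a monomial and $\mathcal W\equiv\pm1$.
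\end{lem}
\begin{proof}
It suffices to prove this along a subsequence, so we may fix the supports of the polynomials. Their tropicalizations cut $\R^n$ into chambers and walls. The existence of a point at which prescribed terms dominate by a given margin is decided by finitely many linear forms in the logarithms of the moduli of the coefficients. We may assume that each form is bounded or tends to $\pm\infty$. Change these logarithms by bounded amounts so that the bounded forms vanish. The decomposition then has a fixed combinatorial type, and each chamber and wall contains points where the margin tends to infinity.

Translate to these points and pass to the limit. In a chamber, each profile $U$ becomes linear in $\log|w|$, with a slope $m(U)$. On a wall, in suitable monomial coordinates $(w_1,w')$, each polynomial becomes a monomial times a polynomial in $w_1$. So $U$ has a slope $m'(U)\in\R^{n-1}$ in $w'$, and orders $\ord_cU\in\Z_{\geq0}$ at the points $w_1=c\in\C^*$. Across the wall, $m(U)$ jumps by $(\sum_c\ord_cU,0)$. The estimate \eqref{det} applies to the vectors $m(U)$. Zooming in at $w_1=c$, it also applies to the vectors $(\ord_cU,m'(U))$.

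The limit tuple has constant $\mathcal W$. Integrating $\mathcal W$ over a distant torus on which all its polynomials have a dominant term, we find that $\det(m(X_j))=\pm1$ there. This gives a first chamber with $\det(m(X_j))=\pm1$. We claim that this property passes across every wall.

Let $Q$ be one of $N_jU_0$ and $U_j^++U_j^-$. By Cramer's rule, \eqref{det} and \eqref{sizes},
\[
m(Q)=\sum_lt_l\,m(X_l),\qquad|t_l|\le\frac{C\lambda_j}{E\lambda_l}.
\]
Let $e_l\in\Z$ be the signed maximal minors of $(m'(X_l))$. They are not all zero, and $\sum e_lm'(X_l)=0$. Choose $h$ to maximize $|e_h|\lambda_h$. Eliminating $X_h$, we obtain $m'(Q)=\sum_{l\ne h}t_l'm'(X_l)$, where the $t'_l$ satisfy the same bound as the $t_l$. Now apply \eqref{det} at $c$ to $Q$ and the $X_l$, $l\ne h$:
\[
|e_h|\,\Big|\ord_cQ-\sum_{l\neq h} t_l'\ord_cX_l\Big|\le\frac{C\lambda_j}{E\lambda_h}.
\]
Let $o$ be the maximum of $\ord_cQ/\lambda_j$ over all $j$ and both choices of $Q$. Orders of sections are nonnegative, so $|\ord_cX_l|\le o\lambda_l$. Therefore
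\[
o\le\frac{Co}{E}+\frac{C}{E|e_h|\lambda_h},\qquad\text{and so}\qquad o<\frac1{|e_h|\lambda_h}.
\]
Orders are integers. Hence $\ord_cU_0=\ord_cU_j^\pm=0$ whenever $\lambda_j\le|e_h|\lambda_h$. This includes $j=1$, and every $j$ with $e_j\ne0$.

So $m(U_0)$ does not jump. If $m(X_j)$ jumps, then every $l$ with $e_l\ne0$ satisfies $l<j$, and the jump is a multiple of $\sum e_lm(X_l)=(\pm1,0)$. This proves the claim.

It follows that $F_0$ is a monomial. By induction on $j$, the span of $m(X_1),\dots,m(X_{j-1})$ is the same in all chambers, and so is $m(X_j)$ modulo this span. The vertices of the Newton polytope of $f_j$ are among the slopes $m(X_j)$. Thus, in suitable monomial coordinates, $f_j$ is $w_j$ times a Laurent polynomial in $w_1,\dots,w_{j-1}$. Hence $\mathcal W\equiv\pm1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{triangular}]
On $X_i$, let $\mathcal W_i$ be the norm of $\bigwedge_j\ve\,d\log f_j$, normalized to tend to $1$ when $f_j=w_j$ on a tube. Put
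\[
\mathcal J_i(z)=\fint_{B_\ve(z)}\min(1,|\mathcal W_i-1|).
\]
This is continuous in $z$. Since $\det G=1$, it converges at good sequences to the same expression formed from $|\mathcal W|$. By Lemma \ref{gap} and compactness, there is $\eta_1>0$ such that no limit value lies in $(0,\eta_1]$.

Over a neighborhood of $q$ we have $\mathcal J_i\to0$, and for small $\rho_0$ the set $\mathcal G_i$ meets this region. As $\mathcal G_i$ is connected, $\mathcal J_i\to0$ on all of it. By Lemma \ref{gap}, $F_0$ is a monomial at every sequence in $\mathcal G_i$, so $s_0$ has no zeros on $\mathcal G_i$ for large $i$. The measure $\nu_i$ of $s_0$ is carried by its zeros. Lemma \ref{connected}, with $\rho_0\to0$, now gives (a).

Almost every point of $M_0\cap B_{5r}$ has a neighborhood over which the sections considered are asymptotic to monomials. The set $\mathcal G_i$ meets the tube over it when $\rho_0$ is small. Then $\mathcal W=\pm1$ gives (b), and Cramer's rule and \eqref{det} give (c).
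\end{proof}

\section{The Regular Set and Polyhedral Charts}

We apply Proposition \ref{triangular} twice. When the lattice stays bounded, it shows that the point is regular, and this bounds the size of $S$. That bound lets us verify \eqref{BS} at every Euclidean point, which leads to Theorem \ref{ThrmB}.

\subsection{The Size of the Singular Set}

\begin{lem}\label{criterion}
Let $x_1,\dots,x_n$ be harmonic on an open set $U\subset M$, and let $\Delta\vp=n$ there. Suppose that, on an open subset of $M_0\cap U$ of full measure in $U$, the map $x$ is an integral affine chart and $g=D^2\vp$. Then $U$ is smooth, with local chart $x$ and potential $\vp$.
\end{lem}
\begin{proof}
The matrix $G^{ab}=\langle\nabla x_a,\nabla x_b\rangle$ is locally bounded and has determinant one, so its inverse $G_{ab}$ is locally bounded too. Blowing up $x$ gives $n$ independent harmonic functions of linear growth on any tangent cone, which is therefore $\R^n$. On small balls, $x$ is thus a splitting map up to a bounded linear change. By (F2), it is a bi-Lipschitz chart.

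The functions $\mu_a=G_{ab}\langle\nabla\vp,\nabla x_b\rangle$ lie in $W^{1,2}_{\rm loc}$, by the Bochner inequality. Almost everywhere, $\mu_a=\p\vp/\p x_a$ and $|\nabla\mu_a|^2=G_{aa}$. So they are Lipschitz, and $\vp$ is a uniformly convex $C^{1,1}$ solution of $\det D^2\vp=1$ in the chart. Hence it is smooth. By the Sobolev-to-Lipschitz property, the distance is locally that of $D^2\vp$.
\end{proof}

\begin{prop}\label{codim}
A Euclidean point $p$ is regular if, for some $c>0$ and arbitrarily small $r$, we have $\lambda_1\ge c$ on a third of $B_r(p)$. Moreover, $\dim S\le n-2$.
\end{prop}
\begin{proof}
Where $\lambda_1\geq c$, the ratio $\lambda_n/\lambda_1$ is bounded in terms of $c$. Take $E$ much larger than this bound. By Dirichlet's pigeonhole principle there is $l_0=l_0(c,E)$ such that, for any $k_1$, some multiple $k=lk_1$ with $l\le l_0$ occurs in a vector $(k,\sigma)\in\widehat\Lambda_q$ with $|\sigma|\le\lambda_1/2E$. Taking $k_1=\lfloor\lambda_1/(2El_0r)\rfloor\geq2$ gives \eqref{BS}, with $D$ independent of $r$.

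By Proposition \ref{triangular}(c), each $P_j$ is constant. Since $x_j^\pm$ are subharmonic, they are harmonic. Lemma \ref{sections} also gives sections $u',u''$ of levels $k+1$ and $k-1$, whose slopes at $q$ are $O(\lambda_n)$ and add up to $2\sigma$. By (c), $u'+u''-2u_0$ is constant, and so $\Delta u'=-n(k+1)$. Lemma \ref{criterion} applies with $\vp=u_0-u'$, and $(1,-d\vp)\in\widehat\Lambda$. Thus $p\in\Mr$.

Now let $\gamma>0$, and cover the Euclidean points by countably many $\delta$-Euclidean balls, with $\delta$ small in terms of $\gamma$. On each ball let $\vartheta$ be the weak limit of $|\nabla^2y_i|^2\mm$. Outside a set of finite $\cH^{n-2+\gamma}$-measure, a point $p'$ satisfies $\vartheta(B_s(p'))\le c(n)s^{n-2+\gamma}$ for all small $s$. For such a point, there is $\rho_0$ for which $z_i\to p'$ implies $\rho(z_i)\to0$.

Choose $\rho$, $a$ and $\mathcal V_*$ as in the proof of Lemma \ref{fibre}(b), with $\ell=a\ve$. Then \eqref{compare} holds for each fixed $s<\rho$ and large $i$. So over most of $B_s(p')\cap M_0$, balls of radius $a\ve$ have almost maximal volume. There the rescaled torus fibres have volume $(2\pi)^n$ and injectivity radius at least $ca$, independently of $s$. By Mahler's criterion, $\lambda_1$ is bounded below there, and $p'$ is regular if it is Euclidean. Let $\gamma\to0$, and recall that the non-Euclidean points have dimension at most $n-2$.
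\end{proof}

In particular, the set $U$ in Lemma \ref{criterion} lies in $\Mr$. Since $\cH^{n-1}(S)=0$, the Poincar\'e inequality applies to locally Lipschitz functions on $\Mr$ with integrable gradient. Also, minimizing geodesics between almost all pairs of points avoid $S$, by the segment inequality.

Let $A=D^3\vp$ on $\Mr$. We recall from \cite{Cal58} that the affine and Levi-Civita connections differ by $A/2$, that $\mathrm{Ric}_{ij}=\frac14A_{ikl}A_j{}^{kl}$, and that $|A|\le C/d(\cdot,S)$.

\begin{lem}\label{cubic}
Under the hypothesis of \emph{(F2)}, $\int_{B_r(p)}|A|\le\Psi r^{n-1}$.
\end{lem}
\begin{proof}
Let $\beta$ be the supremum of $\rho^{1-n}\int_{B_\rho(q)}\min(|A|,j)$ over balls with $\rho\leq r$ and $B_{2\rho}(q)\subset B_{2r}(p)$. It is finite. Take a splitting map $y$ at the scale of one of these balls. Bochner's formula gives
\[
\rho^{2-n}\int_{B_\rho}\Big(|\nabla^2y|^2+\sum_a|A(\nabla y^a,\cdot,\cdot)|^2\Big)\le\Psi .
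\]
This controls $|A|$ wherever the Gram matrix of $y$ is within $1/2$ of $I$. At any other regular point, summing the Poincar\'e inequality over dyadic radii gives $s\le\rho/50$ with $\int_{B_s}|\nabla^2y|^2\ge cs^{n-1}/\rho$. By Vitali's lemma, these points are covered by balls with $\sum\rho_l^{n-1}\le\Psi\rho^{n-1}$. Thus $\beta\le\Psi+\Psi\beta$. Let $j\to\infty$.
\end{proof}

\begin{lem}\label{dirichlet}
There is $D=D(n)$ with the following property. If $p$ is Euclidean and $E$ is given, then for arbitrarily small $r$, condition \eqref{BS} can be satisfied on a third of $B_r(p)$.
\end{lem}
\begin{proof}
For $t>0$, let $\Theta_t(q)$ be the minimum of $|k|t+|\sigma|$ over $\widehat\Lambda_q\setminus0$. By Minkowski's theorem, $\Theta_t\le Ct^{1/(n+1)}$. On $\Mr$,
\[
|\nabla\log\lambda_1|\le C|A|,\qquad|\nabla\log\Theta_t|\le C|A|+1/t .
\]
By Lemma \ref{cubic}, the mean oscillation of $\log\lambda_1$ on $B_r(p)$ tends to zero. So $\lambda_1\ge r^{1/(2n+2)}$ on most of $B_r(p)$, for small $r$.

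Fix a large $b$, and put $d(r)=\fint_{B_r(p)}\log\Theta_{br}$. The mean oscillation of the integrand is at most $C/b$ for small $r$. Suppose that on half of $B_r(p)$ there is a minimizer with $|\sigma|>b^2|k|r$. Then $\Theta_{2br}\le(1+1/b)\Theta_{br}$ there, so $d(2r)\le d(r)+C/b$. If this held for all small dyadic $r$, we would have $d(r)\ge(C/b)\log r-O(1)$. For $b=b(n)$ large, this contradicts Minkowski's bound.

Thus, for arbitrarily small $r$, on half of $B_r(p)$ a minimizer has $k\ge1$ and $|\sigma|\le b^2kr$. It satisfies $kr+|\sigma|\le Cr^{1/(n+1)}$, which is at most $\lambda_1/E$ at most of these points.
\end{proof}

\subsection{Polyhedral Charts}

\begin{proof}[Proof of Theorem \ref{ThrmB}]
We may assume that $\pp$ is large. By Lemma \ref{dirichlet}, Proposition \ref{triangular} applies at some small scale $r$, with $\alpha$ as close to $1$ as we like. By Lemma \ref{lipschitz}, $|\nabla x_j^\pm|\in L^{2n\pp}$. Put $\vp=-u_0/k$. Then $\Delta\vp=n$, so $\vp$ is smooth on $\Mr\cap B_{5r}$. It is a potential for $g$ there, since it is one almost everywhere.

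\smallskip
\emph{Convexity.} Near a regular point, approximate an affine chart $x'$, which is harmonic, by harmonic maps $y_i$ on $X_i$ \cite{AH18}. Over $M_0$ we have $dd^cy_i\to0$, and $2|\nabla^2y_i|^2=\Delta|\nabla y_i|^2$ converges locally uniformly to $\Delta|\nabla x'|^2$. The same convergence holds in the sense of measures on the whole neighborhood. So no mass concentrates outside $M_0$, and $dd^cy_i\to0$ in $L^2_{\rm loc}$. By Lemma \ref{basic}, tropical sections are locally semiconvex on $\Mr$. The functions $x_j^\pm$ are then semiconvex with integral gradient. Hence they are convex and locally piecewise affine.

Suppose that the span of $dx_1,\dots,dx_{j-1}$ is parallel. By Proposition \ref{triangular}(c), $P_j$ is constant on the leaves of the corresponding foliation. So the convex function $x_j$ is affine on these leaves, and is locally an affine function plus a convex function on the leaf space. By induction, $dx_1,\dots,dx_n$ define a parallel flag, and each $dx_j$ is parallel modulo the preceding ones. Thus the monodromy is unipotent, and $x=(x_1,\dots,x_n)$ is a volume preserving local homeomorphism on $\Mr\cap B_{5r}$.

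\smallskip
\emph{The chart.} By (F2), $B_{4r}$ is a connected orientable topological manifold, and $S$ does not disconnect it. By \eqref{linear}, $x$ has degree $\pm1$ over a small ball $B$ around $x(p)$. The compact set $\Sigma=x(S\cap\overline B_{4r})$ has dimension at most $(n-2)/\alpha<n-1$. All local degrees agree, so each point of $B\setminus\Sigma$ has exactly one preimage. The inverse has derivative at most $C|\nabla x|^{n-1}\in L^\pp$. The set $\Sigma$ is removable for $W^{1,\pp}$, so the inverse extends continuously to $B$. Its image is closed and dense in $U=x^{-1}(B)\cap B_{4r}$. Hence $x:U\to B$ is a homeomorphism.

\smallskip
\emph{The walls.} Suppose that $x_1,\dots,x_{j-1}$ are harmonic on the chambers of a finite hyperplane arrangement. On such a chamber, $P_j$ is a Lipschitz function of $x_1,\dots,x_{j-1}$ with finitely many possible slopes, all integral. It is locally convex off $\Sigma$, and hence convex, because almost every line misses $\Sigma$. So it is a finite maximum of affine functions. Add its corner hyperplanes to the arrangement. On the new chambers $P_j$ is harmonic, and therefore so are the subharmonic functions $x_j^\pm$.

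After $n$ steps, Lemma \ref{criterion} shows that the chambers lie in $\Mr$. On them, $|D^2\vp|\le C|\nabla x|^{2n-2}\in L^\pp$. At a regular point of a facet, the jumps of $dx_j^\pm$ are nonnegative multiples of the conormal, and add up to the jump of $dP_j$. The latter is bounded in terms of the jumps of $dx_l$, $l<j$. By induction, only finitely many jumps occur. Finally, translate and shrink $B$ so that all the hyperplanes pass through $x(p)=0$.
\end{proof}

\section{Monodromy and the Asymptotics of the Metric}

We now use Theorem \ref{ThrmB} to show that, outside codimension three, the monodromy at a singular Euclidean point is a transvection. We then find the asymptotics of the metric at such a point, and finally treat the conical points.

\subsection{Local Monodromy}

Fix a chart as in Theorem \ref{ThrmB}, with $\pp>n$. On each closed chamber, $\vp$ is $C^{1,\beta}$, with $\beta=1-n/\pp$. At a regular point of a facet, the affine continuation of $x$ from one side differs from $x$ on the other side by an integral shear fixing the facet. We call this shear a \emph{label} of the facet. There are finitely many labels.

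Let $p'$ lie in an open face $\tau$ of codimension $d$, with direction space $V$. Take a ball around $p'$ which meets only the faces adjacent to $\tau$, and is so small that every label occurring on a facet in the ball occurs on that facet arbitrarily near $p'$. A loop in the regular part can be perturbed to cross the walls only in facets, and is then described by a word in the labels. The chambers are convex, so the same word is realized in any smaller ball. Thus there is a well-defined local monodromy group $\Gamma$, acting linearly on the coordinates $x-x(p')$ of a base chamber. It fixes $V$ pointwise. Put $V_\Gamma=\sum_{\gamma\in\Gamma}(\gamma-1)\R^n$.

\begin{lem}\label{local}
The limit of $d\vp$ at $p'$ from the base chamber vanishes on $V_\Gamma$. The point $p'$ is regular if and only if $\Gamma$ is trivial.
\end{lem}
\begin{proof}
The form $d\vp$ is smooth on $\Mr$, and every label occurs arbitrarily near $p'$. So its limits from the various chambers correspond under all labels, and are $\Gamma$-invariant.

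If $\Gamma$ is trivial, the coordinates of the base chamber continue to piecewise linear functions of $x$ which are affine, hence harmonic, on $\Mr$. Their gradients lie in $L^\pp$ with $\pp>2$, and $\dim S\le n-2$, so they are harmonic across $S$. Now apply Lemma \ref{criterion}. The converse is clear.
\end{proof}

\begin{prop}\label{transvection}
Outside a set of dimension at most $n-3$, empty if $n=2$, the group $\Gamma$ at a singular Euclidean point is generated by $1+b\,v\otimes a$. Here $b\ge1$, the vector $v$ and the covector $a$ are primitive, and $a(v)=0$.
\end{prop}
\begin{proof}
In a chart, remove the faces with $d\ge3$. From each face with $d\in\{1,2\}$, remove the points at which $d(\vp|_\tau)$ vanishes on a rational subspace $V'\subset V$ of dimension $3-d$. At the remaining points, $\dim(V_\Gamma\cap V)\le2-d$, by Lemma \ref{local}.

If $d=1$, then $V_\Gamma\subset V$, so $V_\Gamma$ is spanned by one vector $v$, and $a$ is the conormal of $\tau$. If $d=2$, then $V_\Gamma$ injects into $\R^n/V$, on which $\Gamma$ acts unipotently. So again $V_\Gamma=\R v$. Each $\gamma-1$ then has the form $v\otimes a_\gamma$, where $a_\gamma$ annihilates the hyperplane $V+\R v$. In both cases $\Gamma$ is as claimed.

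It remains to estimate the removed set. For $x,x'$ in a closed chamber, put $h=\langle\nabla\vp(x')-\nabla\vp(x),x'-x\rangle$. Consider the convex subset of the chamber on which $\vp$ is within $2h$ of its tangent plane at $x$. Since $\det D^2\vp=1$, it has volume at most $Ch^{n/2}$. It contains $x$, $x'$ and a ball of radius $ch^{1/(1+\beta)}$. Hence
\[
|x'-x|\le Ch^{\frac n2-\frac{n-1}{1+\beta}} .
\]
Suppose that $x,x'\in\tau$, and that $d\vp$ vanishes on $V'$ at both points. Then $h\le C|x'-x|^\beta|\pi(x'-x)|$, where $\pi:V\to V/V'\cong\R^{n-3}$ is the projection. So the set of such points is a H\"older image of a subset of $\R^{n-3}$, with exponent tending to $1$ as $\pp\to\infty$. The H\"older exponent of $x^{-1}$ also tends to $1$. There are countably many $V'$, and for each $\pp$ countably many charts cover the Euclidean points. Let $\pp\to\infty$.
\end{proof}

\subsection{The Gross--Wilson Asymptotics}

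\begin{prop}\label{GW}
A Euclidean point $p$ with $\Gamma$ as in Proposition \ref{transvection} satisfies Theorem \ref{ThrmA}\emph{(i)}.
\end{prop}
\begin{proof}
\emph{Step 1: The partial Legendre transform.} Choose integral affine coordinates $(s,x',t)\in\R\times\R^{n-2}\times\R$ vanishing at $p$, with $ds=a$ and $\p_t=v$. The functions $s$, $x'$ and $\mu=\p_t\vp$ are single valued, while $t$ changes by multiples of $bs$. They are continuous, and $\mu(p)=0$ by Lemma \ref{local}. They are harmonic on $\Mr$ with gradients in $L^\pp$, so they are harmonic across $S$.

On $\Mr$, regard $K=\vp-t\mu$ as a function of $(s,\mu,x')$, and let $W$ be its Hessian in $(s,x')$. Then
\begin{equation}\label{legendre}
K_{\mu\mu}+\det W=0,\qquad g=(\det W)\,d\mu^2+W .
\end{equation}
Call coordinates of the form $(c_1s,c_2\mu,Bx'+cs)$ \emph{admissible at scale $\rho$} if \eqref{legendre} holds in them for $K/\rho^2$ and $g/\rho^2$. We keep the same letters for them. We may also change $K$ by the space $\mathcal N$ spanned by affine functions, $\mu s$ and $\mu x'$, which does not affect \eqref{legendre}.

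The matrix $W^{-1}$ is the Gram matrix of the parallel covectors $ds,dx'$. So as a map to the symmetric space, $W$ has gradient at most $C|A|$. By Lemma \ref{cubic} and the John--Nirenberg inequality, there are admissible coordinates at each scale $\rho$ in which
\begin{equation}\label{intrinsic}
W^{\pm1}\to I\quad\text{in the $L^\pp$ mean on any fixed multiple of }B_\rho(p),\quad\text{as }\rho\to0,
\end{equation}
for all finite $\pp$. These coordinates form a splitting map, so $(s,\mu,x')$ is a homeomorphism near $p$.

At a nearby singular point, the local monodromy is a nontrivial subgroup of $\Gamma$. Hence $\mu=0$ there, by Lemma \ref{local}. Also $s=0$ there, because the affine monodromy fixes the point. A ball with a proper closed subset of $\{s=\mu=0\}$ removed is simply connected. Thus $S=\{\zeta=0\}$ near $p$, where $\zeta=s+\sqrt{-1}\mu$.

In admissible coordinates there is a unique $\kappa\ne0$ such that $K+\kappa\Real(\zeta^2\log\zeta)$ is single valued. This function is Lipschitz, because on each half-ball $\{\pm s>0\}$ the first derivatives of $K$ are given by finitely many bounded determinations. We compare $K$ with the exact solution
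\[
K_\kappa=Q_0-\kappa\Real(\zeta^2\log\zeta),\qquad Q_0=\tfrac12(s^2-\mu^2+|x'|^2),
\]
whose metric is $(1-3\kappa-2\kappa\log|\zeta|)|d\zeta|^2+|dx'|^2$. Let $\eta$ be the distance in $L^2(B_1)$ from $K-K_\kappa$ to $\mathcal N$.

In the coordinates of \eqref{intrinsic}, both $\kappa$ and $\eta$ tend to zero. To see this, note that every third derivative of $K$ is a derivative of $W$ or of $-\det W$. Away from $S$ these tend to zero smoothly, by Calabi's estimate and elliptic regularity. The period of $dK_{s\mu}$ around $S$ is $\pm4\pi\kappa$, so $\kappa\to0$. The third derivatives of $K-K_\kappa$ then tend to zero as distributions on the whole ball, while its Laplacian and its $(s,x')$-Hessian tend to zero in $L^\pp$. Hence $\eta\to0$.

\smallskip
\emph{Step 2: Improvement.} Put $\hat\eta=\eta+\kappa^4$, and define $a=a(\kappa)=1+O(\kappa)$ by $a^2(1-2\kappa\log(\theta a))=1$. We claim that there are small $\theta$ and $\eta_0$ with the following property. Suppose that $\eta$, $|\kappa|$ and $\|W-I\|_{L^\pp(B_1)}$ are at most $\eta_0$, for a fixed large $\pp$. Then there are admissible coordinates at scale $\theta\rho$, obtained by an admissible change $I+O(\hat\eta)$ followed by $(\zeta,x')\mapsto(\zeta/(\theta a),x'/\theta)$, for which
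\begin{equation}\label{step}
\eta_{\rm new}\le\hat\eta/4,\qquad\kappa_{\rm new}=a^2\kappa\,(1+O(\hat\eta)).
\end{equation}

Consider a sequence with $\eta_0\to0$. We do not yet know the sign of $\kappa$, so we first make the model convex in $s$. Put
\[
e=\tfrac\kappa2s^2\log\frac{|\zeta|^2}{|\zeta|^2+d^2},\qquad d=\exp(-|\kappa|^{-1/2}).
\]
Then $\|e\|_{W^{2,\pp}}=o(\kappa^4)$, and the $(s,x')$-Hessian $W^+$ of $K_\kappa+e$ tends to $I$ uniformly. After adjusting $K$ by $\mathcal N$, the function $w=(K-K_\kappa-e)/\hat\eta$ is bounded in $L^2$ and solves
\[
w_{\mu\mu}+\p_i(a^{ij}\p_jw)=-\Delta e/\hat\eta,\qquad(a^{ij})=\int_0^1\operatorname{cof}(\tau W+(1-\tau)W^+)\,d\tau,
\]
where $i,j$ range over the variables $(s,x')$. The equation holds weakly across $S$, since $w$ is Lipschitz and $S$ has codimension two. The coefficient matrix is bounded below and tends to $I$ in $L^{\pp/n}$. Moser iteration and Caccioppoli's inequality show that a subsequence of $w$ converges in $L^2_{\rm loc}$ to a harmonic function. Let $h_2$ be its second order Taylor polynomial at $0$.

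Harmonic polynomials of degree at most two form the tangent space at $Q_0$ to the quadratic solutions of \eqref{legendre}. So there is a quadratic solution $Q=Q_0+\hat\eta h_2+O(\hat\eta^2)$. Put $J=\det D^2_{x'}Q$ and $\zeta_J=s+\sqrt{-1}\sqrt J\mu$. Then
\[
K_Q=Q-\kappa J^{-1/2}\Real(\zeta_J^2\log\zeta_J)
\]
solves \eqref{legendre} and has the same monodromy as $K$. Also $K_Q-K_\kappa=\hat\eta h_2+o(\hat\eta)$. Therefore the $L^2$ mean of $K-K_Q$ on $B_{2\theta}$ is at most $C\theta^3\hat\eta+o(\hat\eta)$.

Complete the square in $x'$, and rescale $\mu$ and then $\zeta$. This is an admissible change $I+O(\hat\eta)$, and it turns $K_Q$ into $K_{\kappa(1+O(\hat\eta))}$ modulo $\mathcal N$. The final dilation turns $K_\kappa/\theta^2$ exactly into $K_{a^2\kappa}$, by the choice of $a$. This proves \eqref{step}, if $C\theta<1/8$.

\smallskip
\emph{Step 3: Iteration.} Start at a very small scale. At each step, the new coordinates are within a bounded linear change of those in \eqref{intrinsic}. So $\kappa$ is $o(1)$, and $W$ is $o(1)$-close in $L^\pp$ to a constant matrix. Testing against a bump function shows that this matrix is $I+O(\eta+|\kappa|)+o(1)$. The hypotheses of Step 2 therefore persist, and we obtain sequences $\eta_j$ and $\kappa_j\to0$. Put $a_j=a(\kappa_j)$.

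By \eqref{step}, $\hat\eta_j=O(\kappa_j^4)$, and so
\begin{equation}\label{running}
\frac1{\kappa_{j+1}}=\frac1{\kappa_j}-2\log(\theta a_j)+O(|\kappa_j|^3).
\end{equation}
Since $\kappa_j\to0$, this forces $\kappa_j$ to be positive and comparable to $1/j$. In particular, $\hat\eta_j=O(j^{-4})$.

Let $A_j=a_0\cdots a_{j-1}$. Then $\kappa_j/A_j^2$ converges to a positive limit, and $\theta^jA_j\zeta_j$ converges to a coordinate $\zeta_\infty$, both with relative error $O(j^{-3})$. Since $\sum\hat\eta_j/A_j<\infty$, the coordinates $\theta^jx_j'$ converge as well. By \eqref{running}, $1/\kappa_j+2\log(\theta^jA_j)$ converges.

On $\{\theta/4\le|\zeta_j|\le1/2,\ |x'_j|\le1/2\}$, the function $K-K_{\kappa_j}$ solves a uniformly elliptic linear equation with smooth bounded coefficients. So there $g/\rho_j^2$ is, up to a factor $1+O(j^{-4})$,
\[
\kappa_j\big(1/\kappa_j-3-2\log|\zeta_j|\big)|d\zeta_j|^2+|dx_j'|^2,
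\]
where $\rho_j$ is the $j$-th scale, a constant times $\theta^j$. Take for $z$ and $\xi$ suitable constant multiples of $\zeta_\infty$ and $\lim\theta^jx_j'$. These regions cover each cone $|\xi|\le C|z|$ near $p$, and $|\log|z||$ is comparable to $j$ on them. Substituting the limits above gives $g=(-\log|z|+h)|dz|^2+|d\xi|^2+o(1)$.
\end{proof}

\subsection{The Cone Angles}

We can now complete the classification.

\begin{proof}[Proof of Theorem \ref{ThrmA}]
The dimension bound is Proposition \ref{codim}, and Propositions \ref{transvection} and \ref{GW} treat the Euclidean points. By (F1), outside a set of dimension at most $n-3$ (empty if $n=2$), every other point has a tangent cone which is the product of $\R^{n-2}$ and a two-dimensional cone. By Lemma \ref{noboundary}, the link of the latter is not an interval. So the cone is $C_\theta$, with $0<\theta<2\pi$.

Cover a circle around the axis by a finite cyclic chain of small flat balls. Continue flat coordinates along the chain, so that they return rotated by $\theta$. On the rescalings of $M$ converging to this cone, approximate these coordinates by splitting maps $y^{(l)}$.

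By Lemma \ref{cubic} and the segment inequality, we can choose points in the overlaps and join them by geodesics in $\Mr$, in such a way that the integral of $|A|+|\nabla^2y^{(l)}|$ along the $l$-th geodesic tends to zero. We can also arrange that, at the chosen points, the inner products of the gradients of these maps tend to their flat values. The affine and Levi-Civita connections differ by $A/2$. So the linear monodromy around the resulting loop, written in the frame $dy^{(1)}$, converges to the sum of the rotation by $\theta$ and $I_{n-2}$.

This monodromy preserves $\Lambda$, so its trace is an integer. Hence $2\cos\theta\in\Z$, which leaves exactly the seven values in (ii).
\end{proof}

\end{document}
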